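\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Prismatic self-shrinkers]{Prismatic self-shrinkers: two ends in every genus and uniqueness in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\geq1$ we construct a self-shrinker in $\R^3$ of genus $g$, with the symmetries of a $(g+1)$-gonal prism, that has both entropy less than $2$ and exactly two graphical asymptotically conical ends. Ketover obtained such surfaces for large $g$. We then prove that for large $g$ there is, up to rotation, only one properly embedded self-shrinker with this genus and symmetry, with no assumption on its entropy or its ends. Hence the examples of Ketover, Ilmanen--White, Hoffman--Mart\'in--White and Shao--Zou coincide in large genus. Their entropy is $2-(c+o(1))g^{-1}e^{-2\kappa g}$ for explicit constants $c,\kappa>0$.
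\end{abstract}
\maketitle

\section{Introduction}

A surface $\Sigma\subset\R^3$ with unit normal $\nu$ is a \emph{self-shrinker} if its mean curvature equals $\frac12\langle X,\nu\rangle$. Such surfaces model the singularities of mean curvature flow \cite{Hu}. Put
\[
F_{Y,t}(\Sigma)=\frac1{4\pi t}\int_\Sigma e^{-|X-Y|^2/4t},\qquad \lambda(\Sigma)=\sup_{Y,\,t>0}F_{Y,t}(\Sigma).
\]
Self-shrinkers are the critical points of the Gaussian area $F=F_{0,1}$, and $\lambda$ is the entropy of Colding--Minicozzi \cite{CM}. We write $X=(x,z)$, $H=\{z=0\}$ and $C_r=\{x\in H:|x|=r\}$. The symmetry group of a prism over a regular $m$-gon is denoted by $\PP_m$.

Numerical work of Angenent--Chopp--Ilmanen \cite{ACI} pointed to $\PP_{g+1}$-invariant self-shrinkers of genus $g$ resembling two planes joined by a ring of $g+1$ necks. There are now four constructions. Ketover \cite{K} used min-max theory to find examples with entropy less than $2$ for all $g\geq1$. He showed that they tend to $2H$, subsequentially smoothly away from some circle, and that they have two graphical conical ends \emph{if $g$ is large}. Ilmanen--White \cite{IW} used mean curvature flow to find two-ended examples for all $g\geq2$, without an entropy bound. (They remark that an earlier version of their paper also covered genus one.) Hoffman--Mart\'in--White \cite{HMW} gave a different flow construction, and Shao--Zou \cite{SZ} gave a gluing construction for large $g$.

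Our first result obtains the entropy bound and the two ends together in every genus.

\begin{thm}[Two ends in every genus]\label{main}
For every $g\geq1$ there is a properly embedded self-shrinker $\Sigma_g\subset\R^3$ such that:
\begin{enumerate}[(a)]
\item $\lambda(\Sigma_g)<2$.
\item $\Sigma_g$ is $\PP_{g+1}$-invariant and has genus $g$.
\item $\Sigma_g\cap\{z>0\}$ is the graph of a function $u_g$ over the complement in $H$ of $g+1$ disjoint closed topological disks.
\item $\Sigma_g$ has exactly two ends. They are smoothly asymptotic to the cones $z=\pm c_g(\theta)|x|$, where $c_g$ is smooth and positive.
\item $\Sigma_g$ gives a tangent flow at the first singular time of a closed embedded surface of genus $g+1$.
\end{enumerate}
\end{thm}

Our second result says that in large genus (b) alone determines the surface. Kapouleas--Wiygul \cite{KW} characterized the Lawson surfaces in $\mathbb S^3$ in a similar way.

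\begin{thm}[Uniqueness]\label{unique}
There is $g_0$ such that for $g\geq g_0$, every properly embedded $\PP_{g+1}$-invariant self-shrinker of genus $g$ is either $\Sigma_g$ or its rotation by $\pi/(g+1)$ about the $z$-axis.
\end{thm}

To describe $\Sigma_g$ for large $g$, let
\[
\phi_1(r)=M(-\tfrac12,1,\tfrac{r^2}4),\qquad \phi_2(r)=U(-\tfrac12,1,\tfrac{r^2}4),\qquad \cG=\sqrt\pi\,e^{-r^2/4}\phi_1\phi_2,
\]
where $M$ and $U$ are the functions of Kummer and Tricomi. By Lemma \ref{radial}, $\cG$ attains its maximum $\kappa>0$ at a single radius $r_*$. Numerically $r_*\approx1.52$ and $\kappa\approx0.32$; these values are not used.

\begin{thm}[Sharp asymptotics]\label{asym}
As $m=g+1\to\infty$, the following hold along the whole sequence.
\begin{enumerate}[(a)]
\item $\lambda(\Sigma_g)=2-\big(r_*^2e^{-r_*^2/4}+o(1)\big)\,m^{-1}e^{-2\kappa m}$.
\item $\Sigma_g\to2H$ as varifolds, and smoothly on compact subsets of $H\setminus C_{r_*}$,
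\[
e^{\kappa m}u_g\to2\sqrt\pi\,r_*e^{-r_*^2/4}\,\phi_1(\min(|x|,r_*))\,\phi_2(\max(|x|,r_*)).
\]
\item The $m$ necks are centered at distance $r_*+O(1/m)$ from the origin. After dilation by $me^{\kappa m}/(2r_*)$ about its center, each converges smoothly to the catenoid $|x|=\cosh z$.
\item $e^{\kappa m}c_g\to\sqrt\pi\,r_*e^{-r_*^2/4}\phi_1(r_*)$ uniformly.
\end{enumerate}
\end{thm}

\begin{rmk}
Uniqueness fails for $g=1$, since Angenent's torus \cite{A} is $\PP_2$-invariant. Our $g_0$ is not effective. For $g<g_0$ we do not prove that the min-max surface of \cite{K} is the surface $\Sigma_g$ constructed here.
\end{rmk}

\subsection{Identification of the known families}
It was expected in \cite{K,IW,SZ} that their constructions give the same surfaces. Theorem \ref{unique} confirms this in large genus.

\begin{cor}
For large $g$, the genus $g$ self-shrinkers of \cite{K} and \cite{IW}, the regular polygon self-shrinkers of \cite{HMW}, and the two-ended self-shrinkers of \cite{SZ} are all congruent to $\Sigma_g$. In particular they all satisfy Theorems \ref{main} and \ref{asym}.
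\end{cor}

\subsection{Sketch}
Theorem \ref{main} uses the continuity scheme of Ilmanen--White \cite{IW}. One flows a family of wheel-shaped surfaces. At one end of the family the holes close up, at the other the spokes pinch, and in between a singularity of positive genus forms at the origin. The new point is a family of very flat wheels for which $F_{0,t}<2$ at every relevant scale. As in the catenoid estimate \cite{KMN}, the holes are opened with a logarithmic cutoff. We also give a short proof of the continuity argument that covers genus one.

For Theorem \ref{unique} we take arbitrary symmetric self-shrinkers of genus $m-1\to\infty$. Their upper halves are planar domains, so Hersch's argument, applied to half of the surface as in \cite{KKMS}, bounds the entropy. We then identify the rotationally symmetric limit as $2H$, adapting arguments of \cite{K,IW}. A blow-up analysis shows that the necks are catenoids, and an energy argument shows that their size $\tau$ is exponentially small.

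From then on powers of $m$ are negligible against powers of $\tau$. This allows us to compare the surface with a Green's function of the stability operator on $H$, and to repeat the comparison for the difference of two solutions. The resulting matching equations are those of Kapouleas's linearized doubling method \cite{Kap,KM}. Shao--Zou \cite{SZ} solved them in this setting, and the radius $r_*$ appears there. We show that every symmetric self-shrinker of this genus has to satisfy them.

Section \ref{prelim} collects background. Sections \ref{areas} and \ref{existence} prove Theorem \ref{main}. Sections \ref{genus}--\ref{necks} describe an arbitrary symmetric self-shrinker of large genus. Theorems \ref{asym} and \ref{unique} are proved in Sections \ref{matching} and \ref{uniqueness}. Section \ref{appendix} is an appendix containing the linear estimates.

\section{$\PP_m$-invariant self-shrinkers}\label{prelim}

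\subsection{Prismatic symmetry}
Throughout, $m=g+1$, $(r,\theta)$ are polar coordinates on $H$, and $Z$ is the $z$-axis. The \emph{mirrors} are $H$ and the vertical planes at angles $\theta\in\frac\pi m\Z$. Reflections in the vertical mirrors generate a group $\V_m$ with rotation subgroup $\Z_m$. Together with the reflection in $H$ they generate $\PP_m$. Let $\mathcal W=\{0<\theta<\pi/m\}\subset\R^3$.

A connected, properly embedded, invariant surface other than a plane is orthogonal to each mirror that it meets. It therefore misses the origin. We write $\Sigma^+=\Sigma\cap\{z>0\}$ and $\gamma(x)=e^{-|x|^2/4}$. The stability operator of a self-shrinker is
\[
L=\Delta-\tfrac12\langle X,\nabla\,\cdot\,\rangle+|A|^2+\tfrac12,
\]
and $Lz=|A|^2z$.

\subsection{Known results}
Besides Allard's theorem, Huisken's monotonicity formula \cite{Hu} and White's local regularity theorem \cite{W1}, we use the following. Self-shrinkers are always properly embedded.
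\begin{enumerate}[(K1)]
\item A self-shrinker is connected and unstable, and $\lambda=F<\infty$ \cite{CM,CM2,DX}.
\item A self-shrinker of genus zero is a plane, a round sphere or a round cylinder \cite{B}. There is $\varepsilon_0>0$ such that the entropy of every other self-shrinker exceeds that of the cylinder by at least $\varepsilon_0$ \cite[Corollary 1.2]{BW}.
\item On a self-shrinker, $\int|\nabla f|^2e^{-|X|^2/4}\geq\frac14\int f^2e^{-|X|^2/4}$ for all $f$ in the weighted space $H^1$ with weighted mean zero \cite[Theorem 1.1]{BT}.
\item Consider properly embedded surfaces in an open set, minimal for smoothly converging metrics, with locally bounded area and genus. Their total curvature is locally bounded. A subsequence converges to a smooth embedded minimal surface, smoothly off a discrete set. A two-sided component of the limit is stable if its multiplicity exceeds one, and otherwise the convergence to it is smooth. Isolated singularities of embedded minimal surfaces of finite area and genus are removable \cite[Theorem 2.1 and Appendix]{W2}.
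\item The tangent flows of a closed embedded surface in $\R^3$ at its first singular time are given by smooth self-shrinkers of multiplicity one \cite{BK}.
\item Suppose in (K5) that the initial surface is connected and symmetric in $H$, with $\langle\nu,e_3\rangle\geq0$ on its upper half, and that the self-shrinker $\Sigma$ has positive genus. Then $\Sigma^+$ is a graph of at most linear growth. If $\Sigma$ is noncompact and $\Sigma\cap H$ is compact, then $\Sigma$ is smoothly asymptotic to a cone $|z|=c(\theta)|x|$ with $c$ smooth and positive \cite[Theorem 4.8]{IW}.
\end{enumerate}

\section{Gaussian area estimates}\label{areas}

Fix $m\geq2$. We will choose $\Lambda$ large, then $h$ small, then $R$ large.

Angenent's torus with axis $Z$ lies in $\{|z|<A_0r\}$ for some $A_0$. Choose a smooth function $u_0(r)$ with
\begin{equation}\label{u0}
u_0=h\ \text{ for }r\leq5,\qquad 0\leq ru_0'\leq2u_0,\qquad u_0=A_0r\ \text{ for large }r.
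\end{equation}
Fix a dilate $\mathbb T$ of the torus contained in $\{|z|<u_0,\ r>5\}$, and let $T_0$ be its extinction time. We take $R$ so large that $\mathbb T\subset B_{R/8}$.

Let $\sigma$ be the $\Z_m$-invariant function on $H$ equal to $((\log r)^2+\theta^2)^{1/2}$ for $|\theta|\leq\pi/m$. The set $\{\sigma<\pi/m\}$ consists of $m$ disjoint topological disks in the annulus $\mathcal N=\{1/5<r<5\}$. Let $\eta$ be a smooth, odd, nondecreasing function with $\eta'(0)>0$ and $\eta=1$ on $[1,\infty)$. For $0<\rho<\pi/m$ put
\begin{gather*}
\rho'=\min\big(e^\Lambda\rho,\ \rho+e^\Lambda h^{1/3},\ \tfrac12(\rho+\pi/m)\big),\\
f_\rho=u_0^2\;\eta\Big(\frac{\log(\sigma/\rho)}{\log(\rho'/\rho)}\Big)\,\eta\Big(2-\frac rR\Big),\qquad M_\rho=\{z^2=f_\rho(x)\}.
\end{gather*}
Zero is a regular value of $f_\rho$. So $M_\rho$ is a smooth closed $\PP_m$-invariant surface of genus $m$, depending continuously on $\rho$ in $C^\infty$. Its outward normal satisfies
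\begin{equation}\label{mono}
\langle\nu,e_3\rangle\geq0\ \text{ in }\{z>0\},\qquad\langle\nu,\partial_\theta\rangle\leq0\ \text{ in }\mathcal W.
\end{equation}
These are the inequalities that define the wheels of \cite{IW}.

\begin{prop}\label{area}
The parameters can be chosen so that $F_{0,t}(M_\rho)<2$ for all $0<\rho<\pi/m$ and $0<t\leq T_0$.
\end{prop}

\begin{proof}
The constants $c,c_0,C$ below are independent of the parameters. Let $k_t=(4\pi t)^{-1}e^{-r^2/4t}$ and $\omega=\min(1,h^2/t)$.

On the graph of $u_0$ put $s^2=r^2+u_0^2$. By \eqref{u0},
\[
r\sqrt{1+u_0'^2}\leq r+u_0u_0'=ss'.
\]
Hence this graph has $F_{0,t}\leq e^{-h^2/4t}$. Its part over $\mathcal N$ contributes exactly $e^{-h^2/4t}\int_{\mathcal N}k_t$. Let $u=\sqrt{f_\rho}$ and $W=(1+|\nabla u|^2)^{1/2}$. The part of $M_\rho^+$ over $\mathcal N$ contributes at most $\int_{\mathcal N}k_t+I$, where
\[
I=\int_{\rho<\sigma<\rho'}(W-1)k_t-\int_{\sigma<\rho}k_t .
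\]
Since $\sup_t\int_{\mathcal N}k_t<1$, we obtain
\begin{equation}\label{gain}
F_{0,t}(M_\rho^+\cap\{r\leq R\})\leq1-(1-e^{-h^2/4t})\Big(1-\int_{\mathcal N}k_t\Big)+I\leq1-c_0\omega+I.
\end{equation}

We claim that $I\leq c_0\omega/2$. Let $E=\int_{\rho<\sigma<\rho'}(W-1)$. From $W-1\leq|\nabla u|$ and the coarea formula, $E\leq Ch$.

If $\rho\leq h^{1/3}$, then $\rho'=e^\Lambda\rho$ and there is a better bound. On $\{\sigma\leq e\rho\}$ we have $u\leq Ch\Lambda^{-1/2}$, and the level curves have length at most $C\rho$. On the rest we use $W-1\leq|\nabla u|^2$ and $|(\sqrt\eta)'(s)|\leq Cs^{-1/2}$. This gives
\begin{equation}\label{excess}
E\leq Ch\rho\Lambda^{-1/2}+Ch^2\Lambda^{-1}\log\Lambda\qquad(\rho\leq h^{1/3}).
\end{equation}

Let $\bar k$ be the maximum of $k_t$ on $\{\sigma\leq\rho'\}$, attained where $\log r=-\rho'$. Then $\bar k\leq t^{-1}e^{-1/(100t)}$, and in particular $h^2\bar k\leq C\omega$. If $t\leq h^{1/4}$, then $\bar k\leq h^2\leq\omega$ for small $h$, so $I\leq Ch\omega$.

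Suppose $t\geq h^{1/4}$, and let $\rho_0=\min(\rho,h^{1/3})$. The set $\{\sigma<\rho\}$ contains a region of area at least $c\rho_0^2$ on which $\log r\leq-\rho'+(e^\Lambda+2)h^{1/3}$. For small $h$ we have $k_t\geq\bar k/2$ there. Thus $I\leq\bar k(E-c\rho_0^2)$. This is negative if $\rho\geq h^{1/3}$. Otherwise \eqref{excess} and Young's inequality give $I\leq C\omega\Lambda^{-1}\log\Lambda$. The claim follows for $\Lambda$ large and $h$ small.

Finally, $M_\rho\cap\{r\geq R\}$ has area $O(R^2)$. Its contribution to $F_{0,t}$ tends to zero as $R\to\infty$, uniformly for $t\leq T_0$, while $\omega\geq\min(1,h^2/T_0)$. The proposition follows from \eqref{gain}.
\end{proof}

\section{Existence of $\Sigma_g$}\label{existence}

Let $M(t)=\partial K(t)$, $0\leq t<T=T(\rho)$, be the maximal smooth mean curvature flow of $M_\rho$, with $K(t)$ compact.

\begin{lemma}\label{link}
Suppose that a torus similar to Angenent's, with lifespan $t_1$, is disjoint from $M(t)$, and that one of its parallels is not contractible in $\R^3\setminus M(t)$. Then $T\leq t+t_1$.
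\end{lemma}

\begin{proof}
Both properties persist while the two flows are smooth. If $T>t+t_1$, the parallel shrinks to a point while $M$ stays smooth. But small loops in the complement of a smooth surface are contractible.
\end{proof}

Applying this to $\mathbb T$ gives $T\leq T_0$. Increase $R$ so that $F_{Y,t}(M_\rho)$ is at most slightly larger than $1$ for $|Y|\geq R/4$ and $t\leq T_0$. Then all singular points lie in $B_{R/4}$. By comparison with spheres, we may also assume that $C_{R/2}$ stays in $K(t)$.

The functions in \eqref{mono} solve $(\partial_t-\Delta)\psi=|A|^2\psi$ and vanish on the relevant mirrors. So both inequalities are strict for $t>0$, and $M(t)^+$ is a graph over the interior of $K(t)\cap H$. Inside $C_{R/2}$, the set $M(t)\cap H$ consists of $m$ closed curves, which bound the \emph{holes}. In particular $M(t)\cap\{r<R/2\}$ has genus $m-1$.

Call the open rays in $H$ at angles $2\pi j/m$ \emph{hole rays}, and the closed rays at angles $(2j+1)\pi/m$ \emph{spokes}. These rays can meet $M(t)$ only orthogonally. Hence inside $C_{R/2}$ the spokes remain in $K(t)$, and each hole ray leaves $K(t)$ along exactly one segment.

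\begin{lemma}\label{tri}
For each $\rho$, at least one of the following holds.
\begin{enumerate}
\item ($\rho$ is \emph{thick}.) A tangent flow at a point of a hole ray is a vertical cylinder.
\item ($\rho$ is \emph{thin}.) A tangent flow at a point of a spoke is a cylinder about that spoke.
\item ($\rho$ is \emph{critical}.) A tangent flow at the origin has positive genus.
\end{enumerate}
Any singular point on a hole ray is of the first kind. If $\rho$ is thick, then the holes shrink to points and all singular points lie on hole rays.
\end{lemma}

\begin{proof}
Let $(Y,T)$ be singular, with tangent self-shrinker $\Sigma$.

Suppose first that $Y\in\{z>0\}$ or $Y\in\mathcal W$. Let $\psi$ be $\langle\nu,e_3\rangle$ or $-\langle\nu,\partial_\theta\rangle$, respectively. The function $\varphi=\epsilon^2-|X-Y|^2-4(t-t_1)$ solves the heat equation on the flow. Take $\epsilon$ small and $4(T-t_1)<\epsilon^2$. The maximum principle gives $\psi\geq c\varphi$ on $\{\varphi\geq0\}$ for $t\geq t_1$. Hence $\langle\nu,e\rangle>0$ on $\Sigma$ for a fixed vector $e$. The drift Laplacian of this function is $-|A|^2\langle\nu,e\rangle$. Positive supersolutions are constant when the Gaussian area is finite, so $\Sigma$ is a plane, a contradiction. By symmetry, $Y$ lies on a hole ray or a spoke.

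The surface $\Sigma$ is not a sphere, since $M(t)$ is connected and has positive genus. If $Y=0$ and $\Sigma$ is a cylinder, then $\Sigma$ crosses no spoke. So $m=2$ and $\rho$ is thin.

If $Y\neq0$, then $\Sigma$ has genus zero, since otherwise $M(t)\cap\{r<R/2\}$ would contain $m$ disjoint handles. By (K2) and symmetry, $\Sigma$ is a cylinder with vertical, radial or angular axis. On a spoke the axis must be radial, as the spoke is not crossed. Now let $Y$ lie on a hole ray. By \eqref{mono}, a horizontal cylinder has $K$ on its inside. A radial axis then contradicts the second inequality in \eqref{mono}. An angular axis would make the ray pass from the complement of $K(t)$ into $K(t)$ and out again, which is impossible. So the axis is vertical.

In the thick case the circle $\Sigma\cap H$ is a limit of entire hole boundaries, so the holes shrink to points. Every tangent self-shrinker crosses $H$, so there are no other singular points.
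\end{proof}

\begin{lemma}\label{crit}
Some $\rho\in(0,\pi/m)$ is critical.
\end{lemma}

\begin{proof}
Suppose not. Then $(0,\pi/m)$ is the disjoint union of the thick and the thin parameters.

\emph{$T$ is continuous.} It is lower semicontinuous by smooth dependence on initial data. For $t$ near $T$, surround the cylindrical region by a coaxial torus of size $C\sqrt{T-t}$ disjoint from $M(t)$. In the thick case its parallels lie in $K(t)$ and link a vertical line through a hole. In the thin case they lie outside $K(t)$ and link a loop in $K(t)$ made of two spokes and an arc of $C_{R/2}$. The same holds for nearby parameters, so Lemma \ref{link} gives upper semicontinuity.

\emph{Both sets are open.} Let $\rho_i\to\rho$. By upper semicontinuity of the Gaussian density, singular points for $\rho_i$ accumulate only at singular points for $\rho$. If $\rho$ is thick they therefore lie on hole rays, and $\rho_i$ is thick. If $\rho$ is thin, then for $t$ near $T$ there is a closed ball of radius $3\sqrt{T-t}$, centered in a hole and disjoint from $K(t)$. It is also a barrier for $\rho_i$ and survives beyond time $T(\rho_i)$. So $\rho_i$ is not thick.

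\emph{Both sets are nonempty.} If $\rho'\ll h$, a torus of size $C\rho'$ in $K(0)$ encircles a hole, so $T\leq C\rho'^2$. Balls of radius $h/2$ centered on the spokes lie in $K(0)$ and survive longer than this. Thus $\rho$ is not thin. If $\rho=\pi/m-h$ and $h$ is small, a torus of size $Ch$ outside $K(0)$ encircles a spoke at $r=1$, so $T\leq Ch^2$. A ball of fixed radius centered in a hole survives longer than this. Thus $\rho$ is not thick.

This contradicts the connectedness of $(0,\pi/m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\rho$ be critical, and let $\Sigma_g$ be a tangent self-shrinker of positive genus at the origin. It is $\PP_m$-invariant. Huisken's formula and Proposition \ref{area} give
\[
\lambda(\Sigma_g)=F(\Sigma_g)\leq F_{0,T}(M_\rho)<2.
\]
By (K6), $\Sigma_g^+$ is a graph over a component $\Omega$ of $H\setminus\Sigma_g$, and $\Sigma_g$ is the double of $\overline\Omega$. If $\Sigma_g\cap H$ had no closed component, then $\Omega$ would be simply connected and $\Sigma_g$ would have genus zero. So there is a closed component, and it is the limit of an entire hole boundary. By symmetry all $m$ hole boundaries converge, and their limits make up $\Sigma_g\cap H$. Thus $\Omega$ is the exterior of $m$ disjoint disks, and $\Sigma_g$ has genus $m-1$ and two ends. Finally (K6) gives (d).
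\end{proof}

\section{Genus and entropy}\label{genus}

Let $m\geq5$. Call a self-shrinker $S$ \emph{admissible} if it is $\PP_m$-invariant and has genus $m-1$. Write $\Gamma=S\cap H$.

\begin{lemma}\label{top}
Let $S$ be admissible.
\begin{enumerate}[(i)]
\item Let $N\subset S$ be a compact connected $\V_m$-invariant subsurface with $\partial N\cap Z=\emptyset$. Let $b$ be the number of points of $N\cap Z$ plus the number of $\Z_m$-invariant boundary circles. Then either $b=2$ and $N$ has genus $0$, or $b=4$ and $N$ has genus $m-1$.
\item Every $\V_m$-invariant open subset of $S$ has genus $0$ or $m-1$. In particular $S^+$ has genus $0$.
\item If $\Gamma$ has a compact component, then $\Gamma$ is the $\Z_m$-orbit of that component.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a component of a $\V_m$-invariant submanifold, chosen to meet $\overline{\mathcal W}$. Its stabilizer is generated by the reflections in those walls of $\mathcal W$ that it meets. So every component either is $\V_m$-invariant, or lies in two adjacent wedges and has $m$ disjoint rotated copies.

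It follows that invariant boundary circles of $N$ wind once around $Z$, and the others do not wind. The total winding number of $\partial N$ is the intersection number of $N$ with $Z$, so $b$ is even.

Cap off $\partial N$ by disks to get a closed surface $\hat N$. The group $\Z_m$ acts on it with $b$ fixed points and freely elsewhere. If $\hat N/\Z_m$ has genus $q$, the Riemann--Hurwitz formula gives
\[
\operatorname{genus}(N)=mq+\tfrac12(m-1)(b-2).
\]
If $N$ carries all the genus, then $2mq=(m-1)(4-b)$. Since $m\geq5$, this forces $b=4$ and $q=0$. Every $N$ lies in such a subsurface, so $q=0$ always. This proves (i).

A component with $m$ disjoint copies has genus zero, so the first claim in (ii) follows by exhaustion. The second holds because $S^+$ is disjoint from its mirror image.

For (iii), take $N$ large and $\PP_m$-invariant. Reflection in $H$ induces an orientation-reversing involution of the sphere $\hat N/\Z_m$. Its fixed set is a single circle, and this circle contains the image of $\Gamma\cap N$.
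\end{proof}

\begin{lemma}\label{entropy}
Every admissible $S$ has $\lambda(S)\leq16$.
\end{lemma}

\begin{proof}
The surface $S^+$ is connected and has genus zero. By Koebe's theorem there is an injective conformal map $\Phi:S^+\to\mathbb S^2$. By Hersch's lemma we may compose it with a M\"obius map so that its weighted mean vanishes. Extend $\Phi$ evenly to $S$ and apply (K3) to its components:
\[
\tfrac14\int_Se^{-|X|^2/4}\leq\int_S|\nabla\Phi|^2\leq16\pi.\qedhere
\]
\end{proof}

\section{Limit in large genus}\label{limit}

From now on $S_m$ is an arbitrary sequence of admissible self-shrinkers with $m\to\infty$. We pass to subsequences freely, since the final conclusions will not depend on the subsequence.

\begin{prop}\label{twoH}
Along a subsequence, $S_m\to2H$ as varifolds and $\lambda(S_m)\to2$. For some $r_0>0$ the convergence is smooth away from $C_{r_0}\cup\{0\}$, and each neighborhood of $C_{r_0}$ eventually carries all the genus.
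\end{prop}

\begin{proof}
\emph{Step 1: The genus concentrates on a circle.}
By Lemma \ref{entropy}, $S_m$ subconverges to an $F$-stationary integral varifold $V$ with $F(V)=\lim\lambda(S_m)$. It is invariant under all rotations about $Z$ and under reflection in $H$.

Either $S_m$ eventually has genus zero near each point, or, along a subsequence, genus concentrates on some orbit $\mathcal O$ of the rotation group. In the latter case all the genus concentrates there, by Lemma \ref{top}, and so $\mathcal O\subset H$. By (K4), $\spt V$ is smooth and embedded away from $\mathcal O$. The remaining points of nonsmooth convergence form a discrete rotation-invariant set, so they lie on $Z$.

Suppose that there is no such orbit, or that $\mathcal O=\{0\}$. A singularity at the origin is removable, so $V$ is a multiple of a smooth self-shrinker of revolution. The multiplicity is one by instability, and so the convergence is smooth. The limit cannot be compact, because the genus of $S_m$ is unbounded. Hence it is a plane or a cylinder, which contradicts the entropy gap in (K2). Thus $\mathcal O=C_{r_0}$ with $r_0>0$.

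\emph{Step 2: Multiplicities.}
Each component of $\spt V\cap\{z>0\}$ has multiplicity one. Otherwise it is stable. As in \cite{B}, we then test stability with $z\chi$ and use $Lz=|A|^2z$ to get
\[
\int|A|^2z^2\chi^2e^{-|X|^2/4}\leq\int z^2|\nabla\chi|^2e^{-|X|^2/4}.
\]
Let $\chi$ cut off between heights $\epsilon$ and $2\epsilon$ and near infinity. The right side tends to zero. So the component is flat and lies in $H$, which is absurd.

On the other hand, any part of $\spt V$ contained in $H$ has even multiplicity. Indeed, nearly horizontal sheets of $S_m$ cannot meet $H$, and the reflection pairs them.

\emph{Step 3: The limit near the circle.}
The profile of $V$ in a half-plane is a stationary integral $1$-varifold, smooth near $(r_0,0)$ except at that point. Hence in a small solid torus $\mathcal T$ about $C_{r_0}$ it consists of finitely many geodesic arcs issuing from $(r_0,0)$. The boundary of $S_m\cap\mathcal T$ consists of invariant circles. By Lemma \ref{top}, one component $N_m$ of $S_m\cap\mathcal T$ has genus $m-1$ and four boundary circles, and any others are annuli.

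The four arcs in the limit of $N_m$ have unit tangents summing to zero. They therefore form two geodesics through $(r_0,0)$, possibly equal. We claim that both lie in $H$. If they are equal, this follows from Step 2.

Suppose instead that they cross. An annular component would converge smoothly, with $N_m$ on one side of it, so there is none. Both geodesics then have multiplicity one, so neither is horizontal. As the reflection permutes them, neither is vertical.

No component of $\spt V\setminus C_{r_0}$ contains two of the four arcs. Otherwise $S_m$ would contain an annulus joining two boundary circles of $N_m$, and would have genus at least $m$. In particular, the component containing one of the arcs does not meet $H$, since it would then be symmetric and contain the mirror arc too. So either geodesic, continued in $\spt V$, generates a properly embedded self-shrinker of genus zero that crosses $H$ obliquely. This contradicts (K2) and proves the claim.

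Thus $\spt V$ is smooth and contains $H$, and (K1) gives $V=kH$. If $k>2$, then $S_m\cap\mathcal T$ has an annular component. It is a graph disjoint from $H$, and it continues as a graph of constant sign over larger and larger compact subsets of $H\setminus\{0\}$. After normalization these graphs converge to a positive Jacobi field. Then $H\setminus\{0\}$, and hence $H$, is stable, which is false. So $k=2$.
\end{proof}

\section{Necks and ends}\label{necks}

The drift Laplacian of $z$ is $-z/2$. Integrating over $S_m^+$ gives
\begin{equation}\label{flux}
\int_\Gamma\gamma=\frac12\int_{S_m^+}z\,e^{-|X|^2/4}\longrightarrow0.
\end{equation}

\begin{prop}\label{structure}
After rotating $S_m$ by $\pi/m$ if necessary, there are $r=r_m\to r_0$ and $\tau=\tau_m=o(1/m)$ with the following properties. Let $p=(r,0)$, let $p_j$ be its images under $\Z_m$, and let $d(x)=\min_j|x-p_j|$.
\begin{enumerate}[(i)]
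\item $\tau^{-1}(S_m-p)$ converges smoothly to the catenoid $|x|=\cosh z$. The set $\Gamma$ is the orbit of a curve $\{p+\tau(1-w_0(\theta))e^{i\theta}\}$, where $w_0$ is orthogonal to $1$, $\cos\theta$ and $\sin\theta$.
\item $S_m^+$ is the graph of a function $u$ over the exterior $\Omega$ of $\Gamma$. For all $k\geq0$ and $\epsilon>0$ there is $K$ such that, for large $m$,
\[
|\nabla^ku|\leq\epsilon\,d^{1-k}\quad\text{on }\{d\geq K\tau\}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: The smallest scale.}
Let $q_m\in\overline{\mathcal W}$ maximize $|A|$ on $S_m\cap\mathcal T$, and let $\ell_m=1/|A|(q_m)$. Then $\ell_m\to0$ and $q_m$ approaches $C_{r_0}$. The surfaces $(S_m-q_m)/\ell_m$ subconverge smoothly to a nonflat embedded minimal surface $M$ of entropy at most $2$. If $M$ has genus zero, it has finite total curvature, by (K4) applied to its blow-downs.

If $m\ell_m\to\infty$, then $M$ is invariant along a line and hence flat, which is false. Suppose that $m\ell_m$ has a positive finite limit. Then $M$ is periodic, so it has infinite total curvature and contains a handle. Since $S_m^+$ has genus zero, $\Gamma$ passes within $C/m$ of $q_m$. The curvature of $\Gamma$ there is at most $Cm$. By symmetry $\Gamma\cap\mathcal T$ has length bounded below, contrary to \eqref{flux}.

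So $m\ell_m\to0$. A handle of $M$ would now give $m$ disjoint handles in $S_m$. Hence $M$ has genus zero and finite total curvature, and it is a catenoid by L\'opez--Ros \cite{LR}.

\emph{Step 2: Scales up to $1/m$.}
Let $\ell_m\ll s_m\ll1$. Any limit of $(S_m-q_m)/s_m$ has density at least $2$ at the origin and entropy at most $2$. So it is a cone of density $2$.

If $s_m\leq C/m$, the genus is locally zero. By (K4) the cone is then a plane of multiplicity two, and the convergence is smooth off a discrete set $\mathcal B\ni0$. Near each point of $\mathcal B$ the two sheets are joined, for otherwise each would converge smoothly. So two points of $\mathcal B$ produce a handle near the segment between them. The $m$ rotated copies of a handle cannot be disjoint. It follows that
\begin{equation}\label{B}
\mathcal B=\{0\}\ \text{ if }ms_m\to0,\qquad\mathcal B=2\pi r_0\Z e_2\ \text{ if }s_m=1/m.
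\end{equation}
Indeed, in the second case $\mathcal B$ is invariant under this lattice, and any further point would have a translate with $|x_2|\leq\pi r_0$.

The handles at scale $1/m$ must meet $H$. So the reflection in $H$ survives in the limit, as do the reflections in the vertical mirrors, which become planes a distance $\pi r_0$ apart. All of them preserve $\mathcal B$. Hence $q_m$ is within $o(1/m)$ of $H$ and of a wall of $\mathcal W$. After rotating, we may assume that its distance from the $x_1$-axis is $o(1/m)$. This distance is in fact $O(\ell_m)$. Otherwise, at the scale of this distance, a mirror image of $q_m$ would give a second point of $\mathcal B$. We may therefore center all blow-ups on the $x_1$-axis.

The limit planes are now invariant under $x_2\mapsto-x_2$ and $z\mapsto-z$, so they are coordinate planes. By continuity in the scale, the same plane occurs at all scales $\ell_m\ll s_m\leq1/m$. It contains $e_2$ by \eqref{B}. It is not $\{x_1=0\}$, since then $\Gamma\cap\mathcal T$ would have length bounded below. So it is $H$.

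Thus the catenoid has a vertical axis and its waist lies in $H$. The waist gives a compact component of $\Gamma$, and Lemma \ref{top}(iii) shows that $\Gamma$ is its orbit. The implicit function theorem provides a center $p$ and a radius $\tau$ with the stated normalization. This proves (i).

\emph{Step 3: Larger scales.}
For the estimate in (ii) it suffices to show that, whenever $s_m/\tau\to\infty$, the surfaces $(S_m^+-p)/s_m$ converge to $H$ smoothly with multiplicity one, away from the limit of the rescaled points $p_j$. Step 2 gives this for $s_m\leq C/m$. Proposition \ref{twoH} and Allard's theorem give it for $s_m$ comparable to $1$.

Let $1/m\ll s_m\ll1$. The rescaled boundary has length $O(m\tau)\to0$ in each fixed ball, so the limit is stationary. It has half the mass of the cone of Step 2 in each ball about the origin, and it lies in a half-space. So it is $H$, and Allard's theorem applies.

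For $s_m\to\infty$, consider the flows $\sqrt{-t}\,S_m^+$ with $-1\leq t<0$. They have no boundary outside $B_{r_0+1}$, and at each time they converge to $H$ with multiplicity one. By \cite{W1} they converge smoothly on $B_{r_0+6}\setminus B_{r_0+3}$, uniformly for $-\frac12\leq t<0$. This is the required statement.

Together with (i), this shows that $\langle\nu,e_3\rangle$ does not vanish on the connected embedded surface $S_m^+$. Consecutive intersections with a vertical line would give it opposite signs. So $S_m^+$ is a graph, and its domain is $\Omega$.
\end{proof}

Put $\delta=r_0/m$ and $W=(1+|\nabla u|^2)^{1/2}$. The disks $\{|x-p_j|\leq3\delta\}$ are disjoint. The function $u$ solves $\dv(\gamma\nabla u/W)+\gamma u/(2W)=0$, that is,
\begin{equation}\label{graph}
\mathcal Au:=Lu-W^{-2}\nabla^2u(\nabla u,\nabla u)=0,\qquad L=\Delta-\tfrac12x\cdot\nabla+\tfrac12 .
\end{equation}
We regard $\mathcal A$ as a linear operator whose coefficients are determined by $\nabla u$. Testing the equation with $1$ and with $u$ gives
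\begin{equation}\label{ids}
\int_\Omega\frac{\gamma u}W=(4\pi+o(1))\gamma(p)\,m\tau,\qquad\int_\Omega\frac{\gamma|\nabla u|^2}W=\frac12\int_\Omega\frac{\gamma u^2}W .
\end{equation}

\begin{lemma}\label{expo}
$\liminf m^{-1}\log(1/\tau)>0$.
\end{lemma}

\begin{proof}
Suppose that $\log(1/\tau)=o(m)$ along a subsequence. Extend $u$ by zero, and let $t^2=\int\gamma u^2$. By \eqref{ids}, $m\tau\leq Ct$.

For a large fixed $K$ we have $|\nabla u|\leq1$ wherever $u\geq K\tau$. So by \eqref{ids} the functions $\varphi_m=(u-K\tau)_+/t$ are bounded in $H^1(\gamma)$, which embeds compactly in $L^2(\gamma)$. Hence $\varphi_m$ and $u/t$ subconverge in $L^2(\gamma)$ to a radial function $\varphi\geq0$ with $\int\gamma\varphi^2=1$. Off $C_{r_0}$, the convergence of $u/t$ is smooth and $L\varphi=0$.

The function $\varphi_m$ vanishes on $\{d\leq\tau\}$. By symmetry its energy on the disk $\{|x-p|<4\delta\}$ is $O(1/m)$. The Poincar\'e inequality for functions vanishing on a small disk bounds the mean of $\varphi_m^2$ there by $Cm^{-1}\log(\delta/\tau)$, which tends to zero. These disks cover the annulus $\{||x|-r|<\delta\}$, and the circular means of $\varphi_m$ converge uniformly near $r_0$. So $\varphi(r_0)=0$.

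Integrating by parts on each side of $C_{r_0}$ now gives $\int\gamma|\nabla\varphi|^2=\frac12$. By \eqref{ids}, the measures $t^{-2}\gamma|\nabla u|^2W^{-1}dx$ have mass at most $\frac12$. Hence they do not concentrate on $C_{r_0}$. Neither does $t^{-2}(W-1)\,dx$, since $W-1\leq|\nabla u|^2/W$.

Let $Y(x)$ be a compactly supported horizontal vector field. Stationarity of $S_m$ gives
\[
\int_\Omega\gamma We^{-u^2/4}\Big(\dv Y-\tfrac12x\cdot Y-W^{-2}\nabla Y(\nabla u,\nabla u)\Big)=0.
\]
Subtract the identity $\int_H\gamma(\dv Y-\frac12x\cdot Y)=0$ and divide by $t^2$. The holes have area $O(m\tau^2)=o(t^2)$, so in the limit
\[
\int\gamma\Big[\big(\tfrac12|\nabla\varphi|^2-\tfrac14\varphi^2\big)\big(\dv Y-\tfrac12x\cdot Y\big)-\nabla Y(\nabla\varphi,\nabla\varphi)\Big]=0 .
\]
This forces $\varphi'(r_0+)^2=\varphi'(r_0-)^2$. Changing the sign of $\varphi$ outside $C_{r_0}$ therefore gives a nonzero radial element of the $L^2(\gamma)$ kernel of $L$. But that kernel is spanned by $x_1$ and $x_2$.
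\end{proof}

\section{Asymptotics of $\Sigma_g$}\label{matching}

We write $a\lesssim b$ if, for every $\epsilon>0$, we have $a\leq\tau^{-\epsilon}b$ for all large $m$, uniformly in the space variables. By Lemma \ref{expo}, all powers of $m$ and of $\log(1/\tau)$ are $\lesssim1$. Let $U=u/\tau$ and $R_0=r_0+10$. Near $p$ write $y=x-p=\varrho e^{i\theta}$.

\subsection{Away from the necks}
We claim that
\begin{equation}\label{outer}
|\nabla^kU|\lesssim(1+|x|)^{k+2}\quad\text{on }\{d\geq\delta/4\}.
\end{equation}
For $|x|\leq R_0$ this follows from the $L^1$ bound in \eqref{ids} and interior estimates for $\mathcal Au=0$ on balls of radius $\delta/8$.

For $|x|\geq6$ and any vector field $B$ with $|B|\leq1$,
\begin{equation}\label{barrier}
(\mathcal A+B\cdot\nabla)|x|^2\leq4+2|x|-\tfrac12|x|^2<0.
\end{equation}
So on exterior regions these operators satisfy the maximum principle for functions that are $o(|x|^2)$. This gives $U\lesssim|x|^2$ for $|x|\geq R_0$. Interior estimates on balls of radius $1/|x|$ complete the proof of \eqref{outer}.

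\subsection{On the necks}
Parametrize the catenoid and its normal by
\[
\mathcal K=(\cosh s\,e^{i\theta},s),\qquad n=(-\sech s\,e^{i\theta},\tanh s).
\]
Choose a field $N$ along $\mathcal K$, sharing its symmetries, with $\langle N,n\rangle=1$, $N=n$ for $|s|\leq1$, and $N=\coth s\,e_3$ for $|s|\geq2$. Define $s_0$ by $\tau\cosh s_0=\delta$. For $|s|\leq s_0$ the neck is parametrized by $p+\tau(\mathcal K+wN)$, where $w$ is even in $s$ and $w(0,\cdot)=w_0$. On the neck we put $\varrho=\tau\cosh s$. For $s\geq2$ this agrees with $|y|$, and
\begin{equation}\label{Uw}
U(p+\varrho e^{i\theta})=s+w\coth s.
\end{equation}

Let $[w]_k(s)$ be the $C^{k,1/2}$ norm on the part of $[s-1,s+1]\times\mathbb S^1$ inside the domain. Proposition \ref{structure} gives $[w]_3=o(\cosh s)$ uniformly, and \eqref{outer} gives $[w]_3(s_0)\lesssim1$.

Let $J=\partial_s^2+\partial_\theta^2+2\sech^2s$ and $\hat w=\sech s\,(w,\nabla w,\nabla^2w)$. After dilation by $\sech s$, the unit bands of $\mathcal K$ have uniformly bounded geometry. So $\mathcal K+wN$ has normal $\nu=n+O(\hat w)$ and mean curvature
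\[
-\sech^2s\,Jw+\sech s\,\mathcal Q(s,\theta,\hat w).
\]
Here $\nu$ and $\mathcal Q$ are uniformly smooth in their arguments, and $\mathcal Q$ vanishes to second order at $\hat w=0$. Since $\langle p,n\rangle=-r\sech s\cos\theta$, the self-shrinker equation becomes
\begin{gather}
Jw=\tfrac r2\varrho\cos\theta+\mathcal R,\label{neck}\\
\mathcal R=\cosh s\,\mathcal Q-\tfrac\tau2\cosh^2s\,\langle p,\nu-n\rangle-\tfrac12\varrho^2\langle\mathcal K+wN,\nu\rangle.\notag
\end{gather}
As $\langle\mathcal K,n\rangle=s\tanh s-1$, we have
\begin{equation}\label{R}
[\mathcal R]_1\leq C\big(\sech s\,[w]_3+\varrho\big)[w]_3+C(1+|s|)\varrho^2 .
\end{equation}

Apply Lemma \ref{catenoid} to \eqref{neck}. The first term in \eqref{R} is $o(1)[w]_3$ and can be absorbed, so $[w]_3\lesssim\tau^{1-\beta}\varrho^\beta$ for every $\beta\in(1,2)$. Taking $\beta$ near $1$ gives
\begin{equation}\label{w1}
[w]_3\lesssim\varrho,\qquad[\mathcal R]_1\lesssim\varrho^2 .
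\end{equation}
The function
\[
f(s)=\sech s\int_0^s\sigma\cosh^2\sigma\,d\sigma=\tfrac12(s-\tfrac12)\cosh s+O(s^2e^{-s})\quad(s\to\infty)
\]
is even, vanishes at $0$, and satisfies $J(f\cos\theta)=\cosh s\cos\theta$. So $\tilde w=w-\frac{\tau r}2f\cos\theta$ solves $J\tilde w=\mathcal R$. Lemma \ref{catenoid} with $\beta$ near $2$ gives $[\tilde w]_3\lesssim\varrho^2$.

Insert this in \eqref{Uw} and use $s=\log(2\varrho/\tau)+O(\tau^2/\varrho^2)$. For $\sqrt\tau\leq\varrho\leq\delta/2$ and $k\leq2$ we obtain
\begin{equation}\label{inner}
U=\log\frac{2\varrho}\tau+\frac r4y_1\Big(\log\frac{2\varrho}\tau-\frac12\Big)+E(y),\qquad|\nabla^kE|\lesssim\varrho^{2-k}.
\end{equation}

\subsection{Matching}
Let $G_r$ be the Green's function of Lemma \ref{green}, with its data $a$, $b$ and $\mathcal E_r$. In the range of \eqref{inner},
\[
U-G_r=\alpha_0+\alpha_1y_1+E-\mathcal E_r,
\]
where, by Lemma \ref{green}(ii),
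\begin{equation}\label{alpha}
\alpha_0=\log\frac2\tau-a(r),\qquad\alpha_1=\frac r4\alpha_0-\frac12\Big(a'(r)+\frac r4\Big).
\end{equation}
Let $\chi$ be a cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define a smooth $\Z_m$-invariant function $v$ on $H$ by $v=U-G_r$ on $\{d\geq2\sqrt\tau\}$ and
\[
v=\alpha_0+\alpha_1y_1+\chi(\varrho/\sqrt\tau)(E-\mathcal E_r)\quad\text{for }\varrho\leq2\sqrt\tau .
\]
On $\{d\leq2\sqrt\tau\}$ we have $|Lv|\lesssim1$. Elsewhere \eqref{graph}, \eqref{outer} and \eqref{inner} give
\begin{equation}\label{Lv}
Lv=\frac{\tau^2\nabla^2U(\nabla U,\nabla U)}{1+\tau^2|\nabla U|^2},\qquad|Lv|\lesssim\tau^2\big(d^{-4}+(1+|x|)^{10}\big).
\end{equation}
Hence $\|Lv\|_{L^3(\gamma)}\lesssim\tau^{1/3}$. Now $v(p)=\alpha_0$, $\partial_1v(p)=\alpha_1$, and $W^{2,3}$ embeds in $C^1$. So \eqref{Linv} gives
\begin{equation}\label{key}
|\alpha_0|+|\alpha_1|+\|v\|_{W^{2,3}(B_{R_0})}\lesssim\tau^{1/3}.
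\end{equation}

\begin{proof}[Proof of Theorem \ref{asym}]
We prove the statements for the arbitrary admissible sequence $S_m$. By \eqref{alpha}, \eqref{key} and Lemma \ref{green}(iii),
\[
\log\frac2\tau=m\cG(r)+\log\frac mr+o(1),\qquad m\cG'(r)=O(1).
\]
Thus $\cG'(r_0)=0$, and $\cG(r_0)>0$ by Lemma \ref{expo}. Lemma \ref{radial} now gives
\begin{equation}\label{rtau}
r_0=r_*,\qquad r=r_*+O(1/m),\qquad\tau=(2r_*+o(1))\,m^{-1}e^{-\kappa m}.
\end{equation}
This proves (c).

The measures $m^{-1}\sum\delta_{p_j}$ tend to the uniform probability measure on $C_{r_*}$. By \eqref{Linv} and duality, $G_r/m$ converges weakly in $L^2(\gamma)$ to the function \eqref{mean} with $r=r_*$. The convergence is smooth away from $C_{r_*}$ by interior estimates. With \eqref{key} and \eqref{rtau}, this proves (b).

For $|x|\geq2$ one computes $\mathcal A|x|\geq0$ and $\mathcal A(|x|-2/|x|)\leq0$. So for $|x|\geq R\geq R_0$ the maximum principle gives
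\[
\frac{\min_{C_R}u}R\leq\frac{u(x)}{|x|}\leq\frac{\max_{C_R}u}{R-2/R}.
\]
Multiply by $e^{\kappa m}$, and let $|x|$, $m$ and $R$ tend to infinity in this order. Since $\phi_2(R)\sim R/2$, this proves (d).

For (a), we have
\[
2\pi(F(S_m)-2)=\int_\Omega\gamma(We^{-u^2/4}-1)-\int_{H\setminus\Omega}\gamma .
\]
By the second identity in \eqref{ids}, the first integral equals
\[
\int_\Omega\gamma\Big[\frac{(W-1)^2}{2W}+W\Big(e^{-u^2/4}-1+\frac{u^2}4\Big)-\frac{u^2|\nabla u|^2}{4W}\Big].
\]
By \eqref{outer} and \eqref{w1}, the last two terms contribute $\lesssim\tau^4$. The first term contributes at most $Cm\tau^2/K^2+o(\tau^3)$ on $\{d\geq K\tau\}$. On the upper half of the unit catenoid,
\[
\int\frac{(W-1)^2}{2W}\,dx=\pi\int_0^\infty(1-\tanh s)^2\cosh^2s\,ds=\frac\pi2 .
\]
Each hole has area $(\pi+o(1))\tau^2$. Therefore
\[
F(S_m)=2-\big(\tfrac14+o(1)\big)e^{-r_*^2/4}m\tau^2,
\]
and (a) follows from \eqref{rtau}.
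\end{proof}

\section{Uniqueness of $\Sigma_g$}\label{uniqueness}

\begin{proof}[Proof of Theorem \ref{unique}]
If the theorem fails, there are admissible $S_m\neq\bar S_m$ along a sequence $m\to\infty$, both normalized as in Proposition \ref{structure}. Bars denote the quantities attached to $\bar S_m$. By \eqref{rtau}, both sequences have $r_0=r_*$, and $\bar\tau/\tau\to1$. We may therefore use the same $\delta$, the same $s_0$ and the same cutoff radius $\sqrt\tau$ for both.

Lemmas \ref{radial} and \ref{green} give $a''\leq-cm$ near $r_*$ and $|a'|+|a''|\leq Cm$. So \eqref{alpha} and \eqref{key} imply
\begin{equation}\label{param}
|r-\bar r|+\Big|\log\frac{\bar\tau}\tau\Big|\ \lesssim\ |\alpha_0-\bar\alpha_0|+|\alpha_1-\bar\alpha_1|\ \lesssim\ |r-\bar r|+\Big|\log\frac{\bar\tau}\tau\Big|.
\end{equation}
In particular $|r-\bar r|\lesssim\tau^{1/3}$. Let $\Psi$ be the diffeomorphism of Section \ref{greensec} that carries each $p_j$ to $\bar p_j$, and set
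\[
\cD=|r-\bar r|+\Big|\log\frac{\bar\tau}\tau\Big|+\sup_{d\geq\delta/4,\ |x|\leq R_0}|U-\bar U\circ\Psi|.
\]
We show that each estimate of Section \ref{matching} holds for the difference with an extra factor $\cD$.

\emph{Away from the necks.}
Subtracting the two equations \eqref{graph} shows that $u-\bar u\circ\Psi$ solves an equation with operator $\mathcal A+B\cdot\nabla$, where $|B|\leq1$. Its right side comes from $\Psi$ and is supported in $\{d\leq3\delta\}$. On $\{d\geq\delta/4\}$ it is $\lesssim\tau\cD$, together with its derivatives. Interior estimates and \eqref{barrier} give
\begin{equation}\label{outer2}
|\nabla^k(U-\bar U\circ\Psi)|\lesssim\cD(1+|x|)^{k+2}\quad\text{on }\{d\geq\delta/3\}.
\end{equation}

\emph{On the necks.}
By \eqref{Uw}, \eqref{outer} and \eqref{outer2}, we have $[w-\bar w]_3(s_0)\lesssim\cD$. The leading terms on the right of \eqref{neck} differ by $O(\cD\varrho)$. The formula for $\mathcal R$ shows that $\partial_r\mathcal R$ and $\tau\partial_\tau\mathcal R$ obey the bound \eqref{R}. By \eqref{w1}, changing the parameters therefore changes $\mathcal R$ by $\lesssim\cD\varrho^2$. Changing $w$ to $\bar w$ changes it, in the norm $[\,\cdot\,]_1$, by at most
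\[
C\big(\sech s\,([w]_3+[\bar w]_3)+\varrho\big)[w-\bar w]_3 .
\]
The factor in front of $[w-\bar w]_3$ is $o(1)$, and it is also $\lesssim\varrho$.

Lemma \ref{catenoid} with $\beta$ near $1$ now gives $[w-\bar w]_3\lesssim\cD\varrho$. Hence $[\mathcal R-\bar{\mathcal R}]_1\lesssim\cD\varrho^2$. A second application, with $\beta$ near $2$, shows that the two functions $\tilde w$ differ by $\lesssim\cD\varrho^2$ in $[\,\cdot\,]_3$.

A given point $y$ corresponds to values of $s$ on the two necks that differ by $O(\cD)$. This costs one derivative of $\tilde w$. The explicit error terms in \eqref{inner} keep their bounds under $\partial_r$ and $\tau\partial_\tau$. Thus
\begin{equation}\label{inner2}
|\nabla^k(E-\bar E)|\lesssim\cD\varrho^{2-k}\qquad(k\leq2,\ \sqrt\tau\leq\varrho\leq\delta/2).
\end{equation}

\emph{Matching.}
On $\{d\leq2\sqrt\tau\}$, the estimates \eqref{param}, \eqref{inner2} and Lemma \ref{green}(i) give $|Lv-(L\bar v)\circ\Psi|\lesssim\cD$. Elsewhere \eqref{outer2} and \eqref{inner2} bound this difference by $\cD$ times the bound in \eqref{Lv}. Moreover, by \eqref{key},
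\[
\|(L\bar v)\circ\Psi-L(\bar v\circ\Psi)\|_{L^3(\gamma)}\lesssim|r-\bar r|\,\|\bar v\|_{W^{2,3}(B_{R_0})}\lesssim\tau^{1/3}\cD .
\]
So $\|L(v-\bar v\circ\Psi)\|_{L^3(\gamma)}\lesssim\tau^{1/3}\cD$, and \eqref{Linv} yields
\[
|\alpha_0-\bar\alpha_0|+|\alpha_1-\bar\alpha_1|+\sup_{B_{R_0}}|v-\bar v\circ\Psi|\lesssim\tau^{1/3}\cD .
\]
By \eqref{param}, the first two terms of $\cD$ are $\lesssim\tau^{1/3}\cD$. So is the third, by Lemma \ref{green}(i) and because $U=G_r+v$ on $\{d\geq\delta/4\}$. Hence $\cD\lesssim\tau^{1/3}\cD$, and $\cD=0$ for large $m$.

Then $u=\bar u$ on an open set. Both surfaces are connected and real analytic, so $S_m=\bar S_m$. This is a contradiction.
\end{proof}

\section{Stability operators on $H$ and on the catenoid}\label{appendix}

On $L^2(H,\gamma)$ the operator $L$ is self-adjoint. Its eigenfunctions are the Hermite polynomials, and those of degree $j$ have eigenvalue $(1-j)/2$. Linear functions are not $\Z_m$-invariant, so on invariant functions $L^{-1}$ has norm at most $2$. With interior estimates this gives, for invariant $v\in L^2(\gamma)$ and $2\leq q<\infty$,
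\begin{equation}\label{Linv}
\|v\|_{W^{2,q}(B_R)}\leq C(q,R)\,\|Lv\|_{L^q(\gamma)},
\end{equation}
uniformly in $m$.

The function $e^{r^2/8}\psi(t)e^{ik\theta}$, where $t=\log r$, solves $Lv=0$ exactly when
\begin{equation}\label{ode}
\psi_{tt}=(k^2+P)\psi,\qquad P=r^4/16-r^2\geq-4.
\end{equation}

\subsection{Radial solutions}
The radial solutions are spanned by $\phi_1$ and $\phi_2$; see \cite{K,SZ}. We use the following standard facts \cite[Chapter 13]{NIST}. The power series of $\phi_1$ begins $1-r^2/8$, and all its later coefficients are nonpositive. The function $\phi_2$ increases from $-\infty$, with $\phi_2\sim r/2$ at infinity. The Wronskian is
\[
\phi_1\phi_2'-\phi_2\phi_1'=\frac{e^{r^2/4}}{\sqrt\pi\,r}.
\]
The next lemma is essentially contained in \cite[Section 3]{SZ}.

\begin{lemma}\label{radial}
The set $\{\cG>0\}$ is a bounded interval. It contains exactly one critical point $r_*$ of $\cG$, and $\cG''(r_*)<0$.
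\end{lemma}

\begin{proof}
Each $\phi_i$ has a single zero $r_i$, and $r_1<\sqrt8$. The Wronskian gives $\phi_2(r_1)>0$. So $\{\cG>0\}=(r_2,r_1)$. On this interval $\cG$ is a product of two positive solutions of \eqref{ode} with $k=0$. Each satisfies $(\log\psi)_{tt}\leq P<0$.
\end{proof}

\subsection{The Green's function}\label{greensec}
Fix $r_0>0$ and let $\delta=r_0/m$. For $|r-r_0|\leq r_0/100$, let $p=(r,0)$, with images $p_j$, and let $y=x-p$ and $\varrho=|y|$. If $\bar r$ is another such radius with $|r-\bar r|\ll\delta$, let $\Psi$ be the $\Z_m$-equivariant diffeomorphism of $H$ given near $p$ by
\[
\Psi(x)=x+\zeta(\varrho/\delta)(\bar p-p),
\]
and equal to the identity away from the $p_j$. Here $\zeta$ is a cutoff equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$.

\begin{lemma}\label{green}
There is a unique $\Z_m$-invariant $G_r\in L^2(\gamma)$ with $LG_r=2\pi\sum_j\delta_{p_j}$. For $\varrho\leq\delta$,
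\[
G_r=\Big(1+\frac r4y_1\Big)\log\varrho+a(r)+b(r)y_1+\mathcal E_r(y),
\]
and the following hold.
\begin{enumerate}[(i)]
\item For $\epsilon>0$ and $k\leq2$,
\[
|\nabla^k\mathcal E_r|+\frac{|\nabla^k(\mathcal E_r-\mathcal E_{\bar r})|}{|r-\bar r|}\leq C_\epsilon m^C\varrho^{2-k-\epsilon}.
\]
Also $|G_r-G_{\bar r}\circ\Psi|\leq Cm^C|r-\bar r|$ on $\{d\geq\delta/4,\ |x|\leq R_0\}$.
\item $b=\frac12a'+\frac r4a$.
\item $a(r)=m\cG(r)+\log(m/r)+O(m^{-2})$ in $C^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A direct computation gives
\[
L\big[(1+\tfrac r4y_1)\log\varrho\big]=2\pi\delta_p+O(|\log\varrho|).
\]
Subtract from $G_r$ the $m$ rotated copies of $\zeta(\varrho/\delta)(1+\frac r4y_1)\log\varrho$. The remainder $h_r$ must solve $Lh_r=f_r$ for an explicit $f_r$ satisfying, for every $q<\infty$,
\[
\|f_r\|_{L^q}\leq C_qm^C,\qquad\|f_r-f_{\bar r}\circ\Psi\|_{L^q}\leq C_qm^C|r-\bar r|.
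\]
This proves existence and uniqueness. By \eqref{Linv}, bounds of the same form hold for $h_r$ and $h_r-h_{\bar r}\circ\Psi$ in $W^{2,q}(B_{R_0})$, and hence in $C^{1,1-2/q}$.

The function $h_r$ is even in $y_2$. Let $a+by_1$ be its first-order Taylor polynomial at $p$, and let $\mathcal E_r$ be the remainder. This gives (i) for $k\leq1$. Schauder estimates on balls of radius $\varrho/2$ give the case $k=2$.

(iii) Only Fourier modes $k\in m\Z$ about the origin occur in $G_r$. For each of them, the derivative of the coefficient with respect to $\log|x|$ jumps by $m$ across $C_r$. By the Wronskian formula, the mode $k=0$ of $G_r/m$ is
\begin{equation}\label{mean}
\sqrt\pi\,e^{-r^2/4}\phi_1(\min(|x|,r))\,\phi_2(\max(|x|,r)).
\end{equation}
For $k\neq0$ the coefficient on $C_r$ is $m/(\mu_+-\mu_-)$, where $\mu_\pm$ are the logarithmic derivatives of the solutions of \eqref{ode} that decay as $t\to\pm\infty$.

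We have $\mp\mu_\pm>0$ and $\mu'+\mu^2=k^2+P$. This Riccati equation contracts at rate at least $|k|$, forward in $t$ for $\mu_-$ and backward for $\mu_+$. Applying this to the equation and to its first two derivatives gives the usual Liouville--Green estimate $\mu_\pm=\mp|k|+O(1/|k|)$ in $C^2_{\rm loc}$. So the coefficient is $-m/(2|k|)+O(m|k|^{-3})$. Summing over $k$,
\[
G_r(re^{i\theta})=m\cG(r)+\log|1-e^{im\theta}|+O(m^{-2}),
\]
where the error is continuous in $\theta$ and is estimated in $C^2$ as a function of $r$. Letting $\theta\to0$ proves (iii).

(ii) Self-adjointness gives $\gamma(p)G_{\bar r}(p)=\gamma(\bar p)G_r(\bar p)$. Insert the expansions and compare the terms of order $\bar r-r$. This gives $a'-b=b-\frac r2a$.
\end{proof}

\subsection{The catenoid}
We use the notation $J$ and $[\,\cdot\,]_k$ of Section \ref{matching}.

\begin{lemma}\label{catenoid}
Let $1<\beta<2$ and $s_0\geq3$. Suppose that $w$ is smooth on $[-s_0,s_0]\times\mathbb S^1$ and even in $s$, and that $w(0,\cdot)$ is orthogonal to $1$, $\cos\theta$ and $\sin\theta$. Then, with $C_\beta$ independent of $s_0$,
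\[
\sup_s\frac{[w]_3}{\cosh^\beta s}\leq C_\beta\Big(\sup_s\frac{[Jw]_1}{\cosh^\beta s}+\frac{[w]_3(s_0)}{\cosh^\beta s_0}\Big).
\]
\end{lemma}

\begin{proof}
The Fourier modes $|k|\leq1$ have zero Cauchy data at $s=0$. Since $\sech^2s$ is integrable, the solution operators of their equations from $s'$ to $s\geq s'$ are bounded by $Ce^{s-s'}$. As $\beta>1$, variation of constants bounds these modes.

Let $\xi(s)$ be the $L^2(\mathbb S^1)$ norm of the remaining modes. Where $\xi>0$,
\[
\xi''-(4-2\sech^2s)\xi\geq-\|Jw(s,\cdot)\|_{L^2}.
\]
On the other hand,
\[
(\partial_s^2-4+2\sech^2s)\cosh^\beta s\leq(\beta-2)\cosh^\beta s .
\]
So the maximum principle bounds $\xi$. Interior Schauder estimates finish the proof.
\end{proof}

\end{document}
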